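\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
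\newcommand{\cM}{\mathcal{M}}

\title{Vanishing and non-vanishing of $L^p$-cohomology\\ for algebraic groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every linear algebraic group over a non-Archimedean local field of characteristic zero and every $p>1$, we determine the degrees in which $L^p$-cohomology vanishes and those in which it is Hausdorff. The same answer holds for reductive groups in positive characteristic and, for large $p$, for real groups in which a torus element contracts a maximal unipotent subgroup. In degree 2 and rank at least 3 we obtain a necessary and sufficient condition for vanishing for all $p$, which applies to all real algebraic groups as well. Vanishing below the rank for semisimple groups follows, over every local field. The proof combines a quantitative form of Mautner's phenomenon with transference and an induction on unipotent quotients.

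\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20G25, 22E25, 22E41, 43A15.

\vspace*{2mm}\noindent Keywords and Phrases: Linear algebraic groups, $L^p$-cohomology, principal weights, Mautner's phenomenon, transference.
\end{abstract}

\section*{Introduction}

The $L^p$-cohomology of a locally compact second countable group $G$ is the continuous cohomology $H^*_\ct(G,L^p(G))$. Here $1<p<\infty$, the measure is a left Haar measure and $G$ acts by right translations. As a graded topological vector space it is a quasi-isometry invariant \cite[Theorem 1.1]{BR1}. Gromov \cite{Gr} predicted that for a semisimple group of rank $r$ it vanishes in degrees $<r$ and is Hausdorff in degree $r$.

L\'opez Neumann \cite{LN} proved vanishing in degree 2 for most semisimple groups of rank $\geq3$, for all $p$ over non-Archimedean fields and for large $p$ over $\re$. Stern \cite{St} obtained vanishing below the rank for symmetric spaces when $p\le2$. Gromov's prediction was then proved by S.~Bader, Sh.~Bader, U.~Bader and Sauer \cite{BBBS}, who study semisimple groups over local fields of characteristic zero by induction on Levi subgroups. Non-vanishing in degree $r$ is shown in \cite{BR2} for real groups and large $p$, and in \cite{LN2} for non-Archimedean groups.

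In degree 1 semisimplicity is not needed. By Pansu \cite{Pa} and Cornulier--Tessera \cite{CT}, a connected Lie group, or an algebraic group over a local field of characteristic zero, has no first $L^p$-cohomology unless it is hyperbolic, or amenable and unimodular. We look for the corresponding statement in higher degrees.

\begin{ques}
Let $G$ be a linear algebraic group over a local field. For which $k$ is the space $H^k_\ct(G,L^p(G))$ zero, and for which $k$ is it Hausdorff?
\end{ques}

Let $\mathbf G$ be a connected linear algebraic group over a local field $F$, \emph{assumed reductive if $F$ has positive characteristic}, and let $G=\mathbf G(F)$. Complex groups are regarded as real ones. Let $\mathbf T$ be a maximal split torus, of dimension $r$, and let $\mathbf N$ be the unipotent radical of a minimal parabolic $F$-subgroup containing it. By the \emph{weights} we mean those of $\mathbf T$ on the Lie algebra $\fn$ of $\mathbf N$. Their sum, with multiplicities, is denoted by $\delta$. The \emph{principal weights} are those of $\fn/[\fn,\fn]$. For reductive groups they are the simple roots, and in positive characteristic we take this as the definition. We call $G$ \emph{contracting} if $0$ is not in the convex hull of the weights. Set
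\begin{align*}
k_-&=\text{the least number of principal weights of which $\delta$ is a positive combination},\\
k_+&=\begin{cases}r+1&\text{if the weights span $X^*(\mathbf T)\otimes\re$ and $G$ is not contracting,}\\ r&\text{otherwise.}\end{cases}
\end{align*}
Thus $0\le k_-\le r\le k_+$, and $k_-=0$ means that $\delta=0$.

\begin{thm}\label{main}
Suppose that $F$ is non-Archimedean and $p>1$, or that $F=\re$, $G$ is contracting and $p$ is large enough. Then
\[
H^k_\ct(G,L^p(G))\neq\{0\}\quad\text{if and only if}\quad k_-<k\le k_+\ \text{ or }\ k=k_+.
\]
This space is non-Hausdorff if and only if $k_-<k\le k_+$.
\end{thm}

In degree 2 the restrictions on real groups can be lifted. This extends the main theorem of \cite{LN} from semisimple groups to the largest possible class.

\begin{thm}\label{degtwo}
Let $F$ be any local field and suppose that $r\ge3$. If $\delta$ is neither zero nor a positive multiple of a principal weight, then
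\[
H^2_\ct(G,L^p(G))=\{0\}\quad\text{for all }p>1.
\]
Otherwise this space is non-Hausdorff for all large $p$, and for all $p>1$ if $F$ is non-Archimedean.
\end{thm}

For semisimple groups we have $k_-=k_+=r$, and our method covers all exponents in the real case too.

\begin{cor}\label{ss}
Let $G$ be semisimple of rank $r$ over a local field of any characteristic, and let $p>1$. Then $H^k_\ct(G,L^p(G))$ vanishes for $k<r$ and is Hausdorff for $k=r$.
\end{cor}

In characteristic zero the credit for this corollary belongs to \cite{BBBS}; our proof is independent of theirs. In the real case of Theorem \ref{main}, vanishing above the rank is due to Pansu, see \cite{BR2}.

Here are two examples. The cohomology of $\SL(n,\mathbb Q_\ell)\ltimes\mathbb Q_\ell^n$ is non-zero only in degree $n=r+1$. The group $(F^*)^r\ltimes F^{r+1}$ with weights $e_1,\dots,e_r,e_1+\dots+e_r$ has $k_-=1$, so the second alternative of Theorem \ref{degtwo} occurs in every rank.

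We do not treat non-reductive groups in positive characteristic, and we do not compute the reduced cohomology in all degrees. For real groups and exponents outside Theorem \ref{main} our answer is partial; it is given by Theorem \ref{low} and Propositions \ref{torsion} and \ref{rankzero}.

Let us describe the proof. If $\delta$ lies in no cone spanned by $k$ weights, principal or not, then contraction arguments in the style of \cite{Pa,CT,LN} give vanishing up to degree $k$. This is not enough: already for $\SL(4)$ the character $\delta$ is a positive combination of two roots. We discard the non-principal weights by means of Mautner's phenomenon. A convolution operator that becomes zero in suitable proper quotients has matrix coefficients with additional exponential decay. For such an operator we may move $\delta/p$ to a generic nearby point, where the contraction argument applies. The proper quotients are handled by induction, and the resulting homotopies are lifted by transference.

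Several ingredients are borrowed. Cones spanned by few weights are familiar from finiteness properties of solvable groups \cite{Ab,Sch}. The transference argument is that of Calder\'on and Coifman--Weiss \cite{CW}. Estimates in Heisenberg groups play a similar role in \cite{Op,LS}.

Section 1 sets up the groups and the complexes. Section 2 contains the two analytic estimates. Section 3 proves vanishing in low degrees. Section 4 treats the remaining degrees and completes the proofs.

\tableofcontents

\section{Algebraic groups and continuous cohomology}

We replace $G$ by a solvable group and collect the homological tools. From now on we omit the subscript ``ct''.

\subsection{Weights and quotients}

Let $N=\mathbf N(F)$. If $F=\re$, let $A\simeq\re^r$ be the identity component of $\mathbf T(\re)$. Otherwise let $A\simeq\ze^r$ be the group of values of the cocharacters of $\mathbf T$ at a uniformizer. The group $S=A\ltimes N$ is closed and cocompact in $G$ \cite[\S9]{BT}, so it has the same $L^p$-cohomology. We identify a character $\alpha$ with the homomorphism $na\mapsto\log|\alpha(a)|$ on $S$, an element of $\fa^*=\mathrm{Hom}(A,\re)$. We put
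\[\mu=\delta/p.\]

Fix an $A$-stable central series $N=N_1\supset\dots\supset N_{m+1}=\{1\}$ such that $N_i/N_{i+1}\simeq F$ has weight $\alpha_i$. There are closed $A$-stable subgroups $Y_i$, whose weights are positive multiples of $\alpha_i$, with $N_i=Y_iN_{i+1}$. In characteristic zero we take $Y_i=\exp(FX_i)$ for a weight vector $X_i$. In positive characteristic we order the roots by height and take $Y_i$ inside a root group.

In the reductive case $N$ is generated by the simple root groups. In rank two this is the connectedness of the geometry opposite a flag in an infinite Moufang polygon \cite{AVM}, and the general case follows by induction on the height.

A subgroup $R\subset N$ is \emph{admissible} if it is closed, normal in $S$, and algebraic when $F$ has characteristic zero. Non-trivial admissible subgroups are non-compact. In positive characteristic $N$ is a contraction group, so closed $A$-stable subgroups have closed image in $N/R$ \cite[Theorem G]{GW}. Increasing chains of admissible subgroups stabilize. In characteristic zero this holds by dimension. Otherwise, the modulus on $N/R$ of an expanding element of $A$ is a positive integer that drops when $R$ grows.

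The \emph{weights of $N/R$} are the $\alpha_i$ for which $M_i=N_iR/N_{i+1}R$ is non-trivial. Let $C_R$ be the closed convex cone and $U_R$ the vector space that they span.

\begin{lem}\label{weights}
$1.$ An element $a\in A$ acts trivially on $N/R$ if and only if $U_R$ vanishes on $a$.\\
$2.$ If $\delta\in C_R$, then $k_-\le\dim U_R$.
\end{lem}

\begin{proof}
1. If $a$ acts trivially, it neither contracts nor expands a non-trivial $M_i$. Conversely, suppose that $a$ acts trivially on every $M_i$. Going down the series, we see that the elements contracted by $a$ or by $a^{-1}$ lie in $R$. Together with the centralizer of $a$ they generate $N$.

2. In characteristic zero, each weight of $N/R$ is a sum of principal weights lying in $U_R$, and Carath\'eodory's theorem applies. In positive characteristic, $N/R$ is generated by the simple root groups not contained in $R$. By 1, the corresponding simple roots span $U_R$. If $\delta\in U_R$, then all simple roots occur.
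\end{proof}

For $Q=S/R$, let $\rho$ be the isometric action of $S$ by right translations on the $L^p$-space of a \emph{right} Haar measure of $Q$. We denote by $V_Q$ this space with the action $\pi=e^\mu\rho$. Multiplication by $e^{-\mu}$ identifies the right regular representation for the left Haar measure with $V:=V_S$. Our goal is therefore to compute $H^*(S,V)$.

\subsection{Cochain complexes}

We use the following Fr\'echet complexes, which compute the continuous cohomology of a Fr\'echet module $W$ together with its topology \cite[IX, X]{BW}. Let $W^\infty$ be the space of smooth vectors and $\cD$ the convolution algebra of smooth compactly supported measures on $S$. Recall that $W^\infty$ is spanned by $\cD W$ \cite{DM}.

If $F=\re$, let $C^j(W)=\Lambda^j\fs^*\otimes W^\infty$. The differential $d$ is a matrix over the enveloping algebra $U(\fs)$. The group $S$ acts on this complex, trivially up to homotopy. Let $J$ be the average of this action against a probability measure in $\cD$ supported near $1$.

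If $F$ is non-Archimedean, fix a compact open subgroup $K\subset N$, and let $C^j(W)$ be the space of equivariant maps $(S/K)^{j+1}\to W$. It is a countable product $\prod_\sigma W^{K_\sigma}$ with $K_\sigma$ open in $K$, and $d$ is a matrix over $\cD$. Let $J$ be the identity, written as the diagonal matrix of the Haar probability measures of the $K_\sigma$. In this case every matrix is tacitly multiplied by $J$ on both sides.

In both cases $J$ is a chain map with entries in $\cD$, homotopic to the identity. A \emph{row} in degree $j$ is a row vector with finitely many non-zero entries, viewed as a map $C^j(W)\to W$. All our matrices consist of such rows. There is a restriction map
\[\res:H^*(S,W)\to H^*(A,W^\infty).\]
We often use the fact that an $A$-module on which some $1-a$ is invertible has no cohomology.

\begin{lem}\label{restr}
Let $W$ be a Banach $S$-module on which each $g$ has norm $e^{\mu(g)}$.\\
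$1.$ If $F=\re$ and some $a\in A$ satisfies $\alpha_i(a)>\max(0,\mu(a))$ for all $i$, then $\res$ is bijective.\\
$2.$ Let $F$ be non-Archimedean and $W^N=\{0\}$. Put $\widehat W=\varprojlim W^\infty/W^L$, where $L$ runs over larger and larger compact open subgroups of $N$. Then $H^k(S,W)\simeq H^{k-1}(A,\widehat W/W^\infty)$. If $S$ is contracting, then $\res$ is bijective.
\end{lem}

\begin{proof}
1. The kernel of restriction on cochains is filtered by the complexes of $\fa$ with coefficients in $\Lambda^j\fn^*\otimes W^\infty$, $j\ge1$. On these modules $a^n$ tends to zero exponentially.

2. We work with smooth modules. For these $H^j(N,-)=\varprojlim^j(-)^L$. The space $\widehat W^L$ is the kernel of $\widehat W\to W^\infty/W^L$, so completeness gives $H^*(N,\widehat W)=\{0\}$. The group $N$ acts trivially on $\widehat W/W^\infty$. The long exact sequence gives the isomorphism, and identifies $\res$ with the connecting map for $A$. If $a$ expands $N$, then $\sum_{n\geq0} a^n$ inverts $1-a$ on $\widehat W$, so this connecting map is bijective.
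\end{proof}

\subsection{Reduction to the torus}

Let $H'_j$ denote the homology of the topological dual of a cochain complex. An exact complex of Fr\'echet spaces has exact dual. Hence $H'_*$ has long exact sequences, and a continuous chain map that is bijective on cohomology is bijective on $H'_*$.

Let $Q=S/R$ and let $W$ be a Fr\'echet $Q$-module. Let $I$ be a finite sequence of indices $i$ with $M_i\ne\{0\}$, repetitions allowed. We denote by $W_I$ the $A$-module of continuous maps $\prod_{i\in I}M_i\to W$ that vanish as soon as one coordinate is zero. In particular $W_\emptyset=W$.

\begin{lem}\label{devissage}
$1.$ If $H^*(A,W_I)=\{0\}$ whenever $|I|\le k$, then $H'_j(Q,W)=\{0\}$ for $j\le k$.\\
$2.$ If $H^j(A,W_I)=\{0\}$ whenever $I\ne\emptyset$ and $j+|I|\le k$, then $H^j(Q,W)\to H^j(A,W)$ is injective for $j\le k$.
\end{lem}

\begin{proof}
We prove this for all the groups $Q_i=A\ltimes(N_iR/R)$ and all their modules, by induction on $k$ and descending induction on $i$. For $Q_{m+1}=A$ it is clear. Consider the sequence of $Q_i$-modules
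\[0\to W\to C(M_i,W)\to W_{(i)}\to0,\]
which splits as a sequence of Fr\'echet spaces. The middle term is coinduced from $Q_{i+1}$. By Shapiro's lemma we get exact sequences
\[H^{j-1}(Q_i,W_{(i)})\to H^j(Q_i,W)\to H^j(Q_{i+1},W),\]
and reversed ones for $H'_*$. Since $(W_{(i)})_I=W_{(i,I)}$, the induction on $k$ shows that the term involving $W_{(i)}$ is zero for $j\le k$, in both cases.
\end{proof}

\section{Transference and Mautner's phenomenon}

Realize $S$ as a group of upper triangular matrices with $A$ diagonal. Put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$ and $B_t=\{\ell\le t\}$, where $t$ is always a positive integer. A measure $u$ on $S$ has \emph{size} $\le t$ if it is supported in $B_t$ and has total variation at most $e^t$. We write $\|u\|_Q$ for the norm of $\pi(u)$ on $V_Q$.

\subsection{Transference with exponential control}

For admissible $R$ there is a probability measure $\theta_t^R$ on $R\cap B_{O(t)}$ with
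\[\|x\theta^R_t-\theta^R_t\|\le e^{-t}\qquad(x\in R\cap B_t)\]
in total variation. Over $\re$, take the uniform measure on a suitable box in Malcev coordinates. Otherwise take the Haar measure of the compact group generated by $R\cap B_t$. The same construction gives F\o lner sets in $N/R$. Multiplying such a set on the right by a cube of side $O(t)$ in $A$, we get a compact set $\Phi\subset Q$ in the image of $B_{O(t)}$ with $0<|\Phi B_t|\le2|\Phi|$ for the right Haar measure.

\begin{lem}\label{transference}
Let $R,R'$ be admissible, let $u$ have size $\le t$ and let $v\in V_{S/R'}$. Then
\[\|\pi(u)v\|\le2\|u\|_{S/R}\|v\|+e^{O(t)}\sup_{x\in R\cap B_{O(t)}}\|\pi(x)v-v\|.\]
\end{lem}

\begin{proof}
Put $u'=e^\mu u$. Choose a Borel section $s:\Phi B_t\to B_{O(t)}$. Define $f(q)=\rho(s(q))v$ on $\Phi B_t$, and $f=0$ on the rest of $S/R$. For $q\in\Phi$ and $g\in B_t$ we have $s(qg)^{-1}s(q)g\in R\cap B_{O(t)}$. Hence $\rho(s(q))\pi(u)v$ differs from $\int f(qg)\,du'(g)$ by at most the last term of the statement. Now take $L^p$-norms over $\Phi$. By Fubini's theorem, convolution by $u'$ has norm $\|u\|_{S/R}$ on $L^p$-valued functions as well.
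\end{proof}

\subsection{Decay of matrix coefficients}

\begin{prop}\label{mautner}
Let $Q=S/R$ and let $a\in A$ act non-trivially on $N/R$. There are an admissible subgroup $R'\supsetneq R$, a weight $\beta$ of $N/R$ with $\beta(a)\ne0$, and a constant $C$ with the following property. For all $\eta,\eta'\in\cD$ there is $C'$ such that
\[\|\eta'(1-z)g\eta\|_Q\le C'e^{\mu(g)-t}\]
whenever $z\in R'\cap B_t$ and $\beta(g)\ge Ct$.
\end{prop}

\begin{proof}
It is enough to prove the bound $C'e^{-t}$ for the unitary representation $\rho$ on $L^2(Q)$ and for large $t$. Indeed, interpolation with $L^1$ or $L^\infty$ then gives the bound $C'e^{-ct}$ on $L^p$, and we may replace $t$ by a multiple. Write $g=nb$ with $n\in N$ and $b\in A$. We must bound $\langle(1-\rho(z))v,w\rangle$, where $v=\rho(g\eta)v_0$ and $w=\rho(\eta')^*w_0$ for unit vectors $v_0,w_0$.

Bars denote images in $Q$. Let $i$ be the largest index such that $a$ acts non-trivially on $\bar N_i$. Put $Y=Y_i$ and $\beta=\alpha_i$. Then $\beta$ is a weight of $N/R$ and $\beta(a)\neq0$. Inverting $a$, we assume $\beta(a)>0$.

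\emph{Suppose first that $\bar Y$ is central in $\bar N$.} Take $R'=YR$. If $C$ is large, $g^{-1}zg$ has the same image in $Q$ as a matrix at distance at most $e^{-t}$ from $1$. This is clear in characteristic zero. In positive characteristic $A$ acts on $\bar Y$ through the cyclic group $\beta(A)$. So, up to a bounded element, $b^{-1}$ acts as a power proportional to $\beta(g)$ of a fixed element contracting $N$, which gives the claim. It follows that $\|(1-\rho(z))v\|\le C'e^{-t}$.

\emph{Suppose now that $\bar Y$ is not central.} Let $Z=R'/R$ be the closure of $[\bar N,\bar Y]$. Write $N=N^-N^+$, where $a^jxa^{-j}\to1$ for $x\in N^-$ and $a^{-j}xa^j$ stays bounded for $x\in N^+$, as $j\to+\infty$. An element of $\bar N_{i+1}$ is fixed by $a$, so it is trivial if it is also contracted by $a$ or $a^{-1}$. Applying this to commutators, we see that $\bar N^+$ commutes with $\bar Y$, and that $\bar N_{i+1}$ commutes with $\bar N^-$ and with $\bar Y$. Therefore the commutator map $\bar N^-\times\bar Y\to Z$ is bimultiplicative, its values generate $Z$ topologically, and $Z$ is abelian. Conjugation by $n$ changes the elements of $\bar Y$ only by elements of $Z$. In characteristic zero $Z=\exp[\bar\fn^-,X_i]$, so $R'$ is algebraic and
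\begin{equation}\label{comm}
\bar z=\exp[X,X_i]\quad\text{for some }X\in\fn^-\text{ with }\|X\|\le e^{O(t)}.
\end{equation}

\emph{The real case.} Put $X'=\Ad(n)X_i$. In the Lie algebra of $Q$, the element $H=[X,X']$ commutes with $X$ and $X'$, and $\bar z=\exp H$. We have $\|X'v\|\le C'e^{-\beta(g)}$ and $\|Xw\|\le C'e^{O(t)}$. On the spectral subspace $|H|\le e^{-t}$ the operator $1-\rho(z)$ has norm at most $e^{-t}$. Its complement is an integral of Schr\"odinger representations, in which $X=d/ds$ and $X'=\sqrt{-1}\,\hbar s$ with $|\hbar|>e^{-t}$. For functions on $\re$ we have
\[\|f\|_1^2\le2\pi\|f\|_2\|sf\|_2,\qquad\|f\|_\infty^2\le\|f\|_2\|f'\|_2.\]
By H\"older's inequality the complement contributes at most a constant times
\[\big(e^t\,\|v\|\,\|X'v\|\,\|w\|\,\|Xw\|\big)^{1/2},\]
which is $O(e^{-t})$ if $C$ is large.

\emph{The non-Archimedean case.} Disintegrate $L^2(Q)$ over the characters $\psi$ of $Z$. The groups $\bar N^-$ and $\bar Y$ act on each fibre, and only fibres with $\psi(\bar z)\ne1$ contribute. For such a $\psi$ we claim that there are $x\in N^-$ and $y\in Y$, both in $B_{O(t)}$, with $\psi([x,y])\ne1$.

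In characteristic zero this follows from \eqref{comm}. Otherwise let $b_0\in A$ contract $N$, and choose a compact open subgroup $Z_0\subset Z$ such that the groups $Z_j=b_0^{-j}Z_0b_0^j$ increase. The characters trivial on $Z_{-1}$ but not on $Z_0$ form a compact set, so finitely many pairs $(x,y)$ serve for all of them. Their conjugates by $b_0^{-j}$ serve for the characters trivial on $Z_{j-1}$ but not on $Z_j$. Finally, $\psi(\bar z)\neq1$ forces $j\le O(t)$. This proves the claim.

Put $x_j=a^jxa^{-j}$ and $y_l=a^lya^{-l}$. The number $\psi([x_j,y_l])$ depends only on $l-j$, and equals $1$ when $l-j$ is very negative. After replacing $y$ by some $y_l$ with $l\le0$, it equals $1$ for $l<j$ and differs from $1$ for $l=j$. Let $j,l$ range over an interval of $3t$ integers starting at a large multiple of $t$. Then the $x_j$ fix $w$. If $C$ is large, the $ny_ln^{-1}$ fix $v$, so the component $v_\psi$ is an eigenvector of the $y_l$.

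For a subset $E$ of the interval let $x_E=\prod_{j\in E}x_j$. If $E\ne E'$ and $l=\min(E\triangle E')$, then $x_Ev_\psi$ and $x_{E'}v_\psi$ have different eigenvalues for $y_l$. These $2^{3t}$ vectors are thus orthogonal, and they have the same scalar product with $w_\psi$. Bessel's inequality gives $|\langle v_\psi,w_\psi\rangle|\le e^{-t}\|v_\psi\|\|w_\psi\|$. It remains to integrate over $\psi$.
\end{proof}

\section{Vanishing in low degrees}

Let $R$ be admissible. If $F=\re$, let $\Pi_j(R)\subset\fa^*$ be the set of weights of the Lie algebra homology $H_j(\fr)$. Otherwise put $\Pi_0(R)=\{0\}$ and $\Pi_j(R)=\emptyset$ for $j\geq1$. Define
\[k_p=\min\{\,j+\dim U_R\;:\;R\text{ admissible},\ \mu\in\Pi_j(R)+C_R\,\}.\]
Taking $R=\{1\}$ shows that $k_p$ is at most the dimension of the span of the weights. This section proves the following result, for every $F$ and every $p>1$.

\begin{thm}\label{low}
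If $k\le k_p$, then $H^k(S,V)$ is Hausdorff. If moreover $k<r$, it is zero.
\end{thm}

\subsection{Homotopies with coefficients in an algebra}

Let $\cA$ be an algebra of measures on $Q$, or of operators on $V_Q$, containing the image of $\cD$. In the real case, $\cA$ and its ideals are required to be stable under left and right multiplication by $U(\fs)$.

\begin{defn}
A \emph{reduction} over $\cA$ is a chain map $T=J^n-dh-hd$, where $n\ge1$ and $h$ is a matrix over $\cA$. An ideal $\cI\subset\cA$ is \emph{$k$-exact} if the following holds. For every row $P$ over $\cI$ in degree $\le k$ with $Pd=0$, and every $\eta\in\cD$, there are an integer $n$ and a row $\Lambda$ over $\cI$ with $\eta PJ^n=\Lambda d$.
\end{defn}

Products of reductions are reductions.

\begin{lem}\label{raise}
Suppose that $\cI$ is $k$-exact and that some reduction has entries in $\cI$ in degrees $\le k$. Then some reduction vanishes in degrees $\le k$.
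\end{lem}

\begin{proof}
Let $T$ be such a reduction, and assume that it vanishes in degrees $<j$, where $j\le k$. Its rows in degree $j$ are killed by $d$. So $JTJ^n=\Lambda d$ in degree $j$, for a matrix $\Lambda$ over $\cI$. One value of $n$ serves for all rows, because either there are finitely many of them or $J$ is the identity. The reduction $JTJ^n-d\Lambda-\Lambda d$ vanishes in degrees $\le j$ and still has entries in $\cI$ in degrees $\le k$. We conclude by induction on $j$.
\end{proof}

We call $\nu\in\fa^*$ \emph{$k$-regular} for $R$ if, for all $j\le k$ and $\lambda\in\Pi_j(R)$, the point $\nu-\lambda$ lies in no closed cone spanned by at most $k-j$ weights of $N/R$. Give $Q$ the quotient length, still denoted by $\ell$. For a function $\omega=e^{\nu+\varepsilon\ell}$, let $\cM_\omega$ be the convolution algebra of measures $u$ on $Q$ with $\int\omega\,d|u|<\infty$.

\begin{lem}\label{regular}
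Let $\nu$ be $k$-regular for $R$ and let $\varepsilon>0$ be small. There are $n$ and a matrix $h$ over the linear span of $\cD\cM_\omega\cD$ such that $J^n=dh+hd$ in degrees $\le k$, as matrices of measures on $Q$.
\end{lem}

\begin{proof}
Let $W=\omega\, C_0(Q)$, with the action by right translations. Its dual is $\cM_\omega$, and $g$ acts with norm at most $\omega(g)$. Let $\lambda\in\Pi_j(R)$ and $|I|\le k-j$. By separation there is $a\in A$ with $(\nu-\lambda)(a)<0$ and $\alpha_i(a)\ge0$ for $i\in I$. In the non-Archimedean case this uses that the cones are rational. For small $\varepsilon$ the powers of $a$ tend to zero exponentially on $(W\otimes e^{-\lambda})_I$. Lemma \ref{devissage} gives $H'_i(Q,W\otimes e^{-\lambda})=\{0\}$ for $i\le k-j$.

It follows that $H'_i(S,W)=\{0\}$ for $i\le k$. Over $\re$, use the Hochschild--Serre spectral sequence with terms $H_i(\fs/\fr,H_j(\fr)\otimes(W^\infty)')$, and filter $H_j(\fr)$ by characters. In the non-Archimedean case $R$-coinvariants are exact on smooth modules, so inflation from $Q$ to $S$ is bijective on cohomology.

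Let $P$ be a row over the span of $\cD\cM_\omega\cD$, in degree $\le k$, with $Pd=0$. Followed by evaluation at $1$, it is a cycle of the dual complex. So $P=\Lambda d$ for a continuous functional $\Lambda$. Such a functional is a row over $\cM_\omega$, or over the span of $\cM_\omega U(\fs)$ in the real case. Then $\eta PJ=(\eta\Lambda J)d$. Hence the whole algebra is $k$-exact, and Lemma \ref{raise} applies to $J$.
\end{proof}

\subsection{Operators with exponential decay}

Let $\cB_Q$ be the algebra of operators $E$ on $V_Q$ for which there are a constant $C$ and measures $u_t$ on $S$ such that
\begin{equation}\label{approx}
u_t\text{ has size}\le Ct\quad\text{and}\quad\|E-\pi(u_t)\|\le Ce^{-t}\qquad(t\ge1).
\end{equation}
Let $\cA_Q$ be the linear span of $\pi(\cD)\cB_Q\pi(\cD)$. Matrices over $\cA_Q$ act continuously on $C^*(V_Q)$.

\begin{lem}\label{lift}
Let $R\subset R'$ be admissible and $Q'=S/R'$. Letting the same measures act on $V_{Q'}$ defines a norm-continuous surjective homomorphism $\cB_Q\to\cB_{Q'}$. If $E$ is in its kernel, then $\|E\pi(\theta^{R'}_{C't})\|\le C'e^{-t}$, where $C'$ depends on $E$ only through the constant in \eqref{approx}.
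\end{lem}

\begin{proof}
Lemma \ref{transference} gives $\|u\|_{Q'}\le2\|u\|_Q$, so the homomorphism is well defined and continuous. Applied to vectors averaged over $R'$, it also gives
\[\|u\,\theta^{R'}_{C't}\|_Q\le2\|u\|_{Q'}+e^{-t}\]
for $u$ of size $O(t)$ and $C'$ large. Taking $u=u_t$ proves the last assertion. An element of $\cB_{Q'}$ is a sum $\sum_t\pi(v_t)$, with $v_t$ of size $O(t)$ and $\|v_t\|_{Q'}=O(e^{-t})$. The series $\sum_t\pi(v_t\theta^{R'}_{C't})$ lifts it.
\end{proof}

Fix $R$. By Lemma \ref{weights} we can choose finitely many pairs $(R_i,\beta_i)$ as in Proposition \ref{mautner} such that the $\beta_i$ span $U_R$. If $U_R=\{0\}$ we choose none. Let $\cK\subset\cB_Q$ be the intersection of the kernels of the maps $\cB_Q\to\cB_{S/R_i}$. We consider perturbations
\begin{equation}\label{perturb}
\nu=\mu-\sum_is_i\beta_i,\qquad s_i>0.
\end{equation}

\begin{lem}\label{shift}
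Let $E\in\cK$ and $\eta'\in\cD$. If the $s_i$ are small, then for every $\eta\in\cD$ there is $C'$ with
\[\|E\pi(\eta'g\eta)\|\le C'e^{\nu(g)}\qquad(g\in S).\]
The bounds depend on $E$ only through the constant in \eqref{approx}.
\end{lem}

\begin{proof}
Fix $i$, and insert $1=\theta+(1-\theta)$ between $\eta'$ and $g$, where $\theta=\theta^{R_i}_{O(t)}$. Lemma \ref{lift}, applied to $E\pi(\eta')$, bounds the first term by $O(e^{\mu(g)-t})$. Proposition \ref{mautner} gives the same bound for the second term if $t$ is at most a small multiple of $\beta_i(g)$. So the norm is $O(e^{\mu(g)-c\max(\beta_i(g),0)})$, with $c>0$ independent of $\eta$. Now take the geometric mean over $i$.
\end{proof}

For $E'=E\pi(\eta')$ as in the lemma and $u\in\cM_\omega$, we can therefore define
\[(E'\star u)v=\int E'\pi(g)v\,du(g)\qquad(v\in V_Q^\infty),\]
although $\pi(u)$ need not make sense. We extend this notation to matrices.

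\begin{prop}\label{exact}
Suppose that there are $k$-regular points \eqref{perturb} with arbitrarily small $s_i$. Then the ideal $\cI=\cK\cap\cA_Q$ of $\cA_Q$ is $k$-exact.
\end{prop}

\begin{proof}
Let $P$ be a row over $\cI$ in degree $\le k$ with $Pd=0$, and put $P'=PJ$. Choose a $k$-regular $\nu$ for which Lemma \ref{shift} applies to the entries of $P'$. Take $h$ from Lemma \ref{regular} and put $\Lambda=P'\star h$.

The entries of $\Lambda$ are finite sums of integrals $\int E'\pi(g\eta)\,du(g)$ with $u\in\cM_\omega$. Discarding the region $\ell>t/\varepsilon$ changes such an integral by $O(e^{-t})$ in norm. The remaining part of $u$ lifts to a measure of size $O(t)$ on $S$. So the entries lie in $\cB_Q$, and by norm continuity they lie in $\cK$.

Since the entries of $h$ are smooth on both sides, Fubini's theorem gives
\[P'\star(dh)=(P'd)\star h=0,\qquad P'\star(hd)=\Lambda d.\]
Hence $P'J^n=\Lambda d$. Thus $\eta PJ^{n+2}=(\eta\Lambda J)d$ for all $\eta\in\cD$, and $\eta\Lambda J$ is a row over $\cI$.
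\end{proof}

\subsection{Induction on quotients}

\begin{prop}\label{induction}
Let $k<k_p$. For every admissible $R$ there is a reduction over $\cA_{S/R}$ vanishing in degrees $\le k$.
\end{prop}

\begin{proof}
By the chain condition we may assume this for all larger subgroups, in particular for the $R_i$. Lift the corresponding homotopies by Lemma \ref{lift}. We get reductions $T_i$ over $\cA_{S/R}$ whose entries in degrees $\le k$ map to zero in $\cB_{S/R_i}$. The reduction $J\prod_iT_i$ has entries in $\cI$ in degrees $\le k$. By Lemma \ref{raise} and Proposition \ref{exact}, it remains to check that \eqref{perturb} is $k$-regular for small generic $s_i$.

Let $\lambda\in\Pi_j(R)$. If $j+\dim U_R\le k$, then $\mu-\lambda\notin C_R$ by the definition of $k_p$. This persists for $\nu$ because $C_R$ is closed. If $j+\dim U_R>k$, then the cones spanned by $k-j$ weights have dimension less than $\dim U_R$. As $\nu$ ranges over an open subset of $\mu+U_R$, a generic choice of $\nu-\lambda$ avoids them.
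\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Let $T$ be a reduction over $\cA_S$ vanishing in degrees $<k$. It kills the coboundaries of degree $k$ and induces the identity on cohomology. So a $k$-cocycle $c$ is a coboundary if and only if $Tc=0$. This is a closed condition.

Suppose that $k<r$. If the weights do not span $\fa^*$, there is a central element $a\ne1$ in $A$. It commutes with $T$ and acts trivially on cohomology. The components of $Tc$ are therefore $a$-invariant $L^p$-functions, and they vanish.

If the weights span, take $R=\{1\}$. A generic point \eqref{perturb} is $k$-regular, so $\cI$ is $k$-exact. Let $P$ be a row of $T$ in degree $k$, and let $\Delta=\prod_i(1-\pi(x_i))$ with $x_i\in R_i$. Then $\Delta P$ is a row over $\cI$ killed by $d$. For each $\eta\in\cD$ we get
\[\pi(\eta)\Delta Pc=\pi(\eta)\Delta PJ^nc=\Lambda dc=0.\]
So $\Delta Pc=0$ for all choices of the $x_i$. No $R_i$ fixes a non-zero vector of $V$, so we may remove the factors of $\Delta$ one at a time. Hence $Pc=0$.
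\end{proof}

\section{The remaining degrees}

We first show that the bound $k_-$ is sharp. We then treat degrees $r$ and $r+1$ by integrating along cosets of $A$.

\subsection{Non-Hausdorff cohomology}

\begin{lem}\label{closure}
Suppose that $H^k(S,V)$ is Hausdorff. Then, for every $Q=S/R$, the map $\res$ vanishes on the closure of zero in $H^k(S,V_Q)$.
\end{lem}

\begin{proof}
Fix a finite set $\Sigma$ of coordinates of $C^k$, containing all of them in the real case. Let $w$ be a family of smooth vectors of $V^*$ indexed by $\Sigma$. Define a finite family $\partial w$ by $\langle b,\partial w\rangle=\langle db,w\rangle$, and let $\|\partial w\|$ be the sum of the norms of its members. By the open mapping theorem,
\begin{equation}\label{closed}
|\langle db,w\rangle|\le q(db)\,\|\partial w\|\qquad(b\in C^{k-1}(V)),
\end{equation}
where $q$ is a multiple of a finite sum of norms of coordinates and, over $\re$, of their derivatives. By Fubini's theorem and H\"older's inequality, \eqref{closed} also holds on $L^p(S\times Q)$, with $S$ acting by $\pi$ in the first variable only.

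Let $\xi_n$ and $\xi_n'$ be the indicator functions of right F\o lner sets of $S$, normalized in $L^p$ and in its dual. Smooth them on the right by a fixed probability measure in $\cD$, namely the Haar measure of $K$ in the non-Archimedean case. Consider the maps $v\mapsto(s\mapsto\xi_n(s)\rho(s)v)$ from $V_Q$ to $L^p(S\times Q)$, and the similar maps built from $\xi'_n$ between the duals. As $n\to\infty$ they preserve the seminorms and the pairing, and commute with $d$ and $\partial$. So \eqref{closed} holds for $V_Q$.

If $c\in C^k(V_Q)$ is a limit of coboundaries, we get $|\langle c,w\rangle|\le q(c)\|\partial w\|$. By the Hahn--Banach theorem and reflexivity, $\langle c,w\rangle=\langle b,\partial w\rangle$ for some finite family $b$ in $V_Q$. Over $\re$ this gives $Jc=dJb$. In the non-Archimedean case, $c$ agrees with a coboundary on $\Sigma$. As $A$ has a finite free resolution, this implies $\res[c]=0$ when $\Sigma$ is large.
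\end{proof}

\begin{prop}\label{torsion}
Let $k_-<k\le r$, and let $p$ be large if $F=\re$. Then $H^k(S,V)$ is not Hausdorff.
\end{prop}

\begin{proof}
Put $l=k_-$ and write $\mu=\sum_{i=1}^ls_i\gamma_i$, with $\gamma_i$ principal and $s_i>0$. By minimality the $\gamma_i$ are independent. Over $\re$ we assume that $\sum s_i<1$. The group $S$ has a quotient $Q=A\ltimes F^l$ with these weights. Write $A=A_1\times A'$ with $A'=\bigcap\ker\gamma_i$. Then $Q=Q_1\times A'$ with $Q_1=A_1\ltimes F^l$, and $V_Q=L^p(A',V_1)$ for the corresponding module $V_1$ of $Q_1$.

Let $y_i$ be the basis vectors of $F^l$, and let $\psi$ be a bump function concentrated near $1\in Q_1$. For $v\in V_1^\infty$ put
\[\tau(v)=\int_{A_1}\Big\langle\prod_i(1-\pi(y_i))\,\pi(a)v,\psi\Big\rangle\,da.\]
Over $\re$, the integrand is bounded by a Sobolev norm of $v$ times $e^{\mu(a)}\prod_i\min(1,e^{-\gamma_i(a)})$. Otherwise it is $O(e^{\mu(a)}\|v\|)$, and it vanishes when some $\gamma_i(a)$ exceeds a bound depending on the stabilizer of $v$. So $\tau$ is an $A_1$-invariant functional. It is non-zero on a bump function concentrated near $1$. Lemma \ref{restr}, applied to $Q_1$, gives an $l$-cocycle $c_1$ of $Q_1$ with $\tau(\res[c_1])=1$. If $l=0$, take $c_1=1$.

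Since $1\le k-l\le r-l$, the space $H^{k-l}(A',L^p(A'))$ is not Hausdorff. Indeed, it is the $L^p$-cohomology of a Euclidean space, where dilating test forms violates \eqref{closed}. Let $c'$ be a limit of coboundaries in this degree that is not a coboundary. The cross product $c_1\times c'$, inflated to $S$, is a limit of coboundaries in $C^k(V_Q)$. The map $\tau\otimes1$ sends its restriction to the product of the fundamental class of $A_1$ with $[c']$, which is non-zero. Lemma \ref{closure} concludes the proof.
\end{proof}

\subsection{The degree equal to the rank}

In this subsection the weights span $\fa^*$. Choose independent $A$-stable lines $Z_j\simeq F$ in the centre of $N$, of weights $\zeta_j$. In characteristic zero we take lines spanning the centre. Otherwise we take one line in the highest root group of each simple factor. Let $\Omega$ be the interior of the convex hull of the set $\frac1p\sum_i[0,\alpha_i]$ and the points $-\zeta_j$.

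The set $\Omega$ contains the points \eqref{perturb} for $R=\{1\}$ and small $s_i$. It also contains $0$. To see this, let $H\ne0$ be a linear form on $\fa^*$ that is non-negative on all weights. The weights positive on $H$ define a non-trivial normal subgroup of $N$, which contains some $Z_j$. So $H$ is negative at some $-\zeta_j$.

Let $W$ be the Fr\'echet module of functions $f$ on $S$ such that $e^{-\nu}f\in C_0(S)$ for all $\nu\in\Omega$, with the action by right translations.

\begin{lem}\label{pointwise}
Let $z_j\in Z_j$ and $\Delta'=\prod_j(1-\pi(z_j))$. Let $\psi$ be a smooth compactly supported function and $u$ a compactly supported measure on $S$. The formula
\[f_v(g)=\langle\Delta'\pi(u)\pi(g)v,\psi\rangle\]
defines a continuous equivariant map $V^\infty\to W$.
\end{lem}

\begin{proof}
Realize $V$ using the left Haar measure, and let $v=\pi(\eta)v_0$ with $\eta\in\cD$. There is a compact set $B$ with $|f_v(g)|\le C\iint_{B\times B}|v_0(xgy)|\,dx\,dy$. H\"older's inequality and the substitution $s=xgy$ give
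\[|f_v(g)|^p\le C\|v_0\|^p\sup_s|B\cap sB^{-1}g^{-1}|.\]
If $x,x'$ lie in this intersection, then $x^{-1}x'\in B'\cap gB'g^{-1}$ for a fixed compact set $B'$. Integrating along the series $(N_i)$, we find that the intersection has measure at most $C\prod_i\min(1,e^{\alpha_i(g)})$. So $f_v=O(e^\nu)$ for $\nu\in\frac1p\sum_i[0,\alpha_i]$. In particular $f_v$ is bounded.

If $\zeta_j(g)\ge0$, move the factor $1-\pi(z_j)$ past $u$ and $g$. This replaces $\eta$ by measures of bounded support and of density $O(e^{-\zeta_j(g)})$. Hence $f_v=O(e^{-\zeta_j})$. By convexity $f_v=O(e^\nu)$ for all $\nu\in\Omega$. Moreover $f_v$ tends to zero at infinity over compact subsets of $A$, because $v_0\in L^p$. As $\Omega$ is open, $f_v\in W$. Continuity follows from the closed graph theorem.
\end{proof}

\begin{prop}\label{ranknonzero}
Suppose that $G$ is contracting and that the weights span $\fa^*$. Let $p$ be large if $F=\re$. Then the reduced cohomology $\overline H{}^r(S,V)$ is non-zero.
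\end{prop}

\begin{proof}
We may assume $r\geq1$. In Lemma \ref{pointwise}, take $z_j\ne1$, the Dirac mass at $1$ for $u$, and a bump function concentrated near $1$ for $\psi$. Since $0\in\Omega$, the formula $v\mapsto\int_Af_v(a)\,da$ defines a continuous $A$-invariant functional on $V^\infty$. It is non-zero on a bump function concentrated near $1$. By Lemma \ref{restr} it gives a non-zero continuous functional on $H^r(S,V)$.
\end{proof}

\begin{rem}
Bourdon and R\'emy \cite[Introduction]{BR2} asked whether this holds for all Lie groups $\re^r\ltimes N$ with a contracting element such that the real parts of the weights span. They proved it for abelian $N$, for $r=2$ and for Iwasawa groups. The answer is positive in general. In the proofs of Lemma \ref{restr}, Lemma \ref{pointwise} and the proposition, one replaces lines by irreducible real $A$-modules, on which $A$ acts by similarities.
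\end{rem}

Reductive groups are contracting, so the non-contracting case occurs only in characteristic zero. There we use the following elements of the group algebra.

\begin{lem}\label{ore}
Let $F$ have characteristic zero. There are non-zero numbers $c_1,\dots,c_q$ with the following property. For every compact set $B\subset N$ there are $x_1,\dots,x_q\in N$ and $y_i\in Y_i$ such that $x_j^{-1}x_{j'}\notin B$ for $j\ne j'$, and
\[D=\sum_jc_jx_j\in\bigcap_{i=1}^m\co[N](1-y_i).\]
\end{lem}

\begin{proof}
Let $\Gamma$ be the subgroup of $\mathbf N(F[t_1,\dots,t_m])$ generated by the elements $\exp(t_iX_i)$. It is finitely generated, torsion-free and nilpotent, so $\co[\Gamma]$ is an Ore domain. The left ideals $\co[\Gamma](1-\exp(t_iX_i))$ thus contain a common non-zero element $\sum c_jx_j(t)$, with the $x_j(t)$ distinct. For $j\neq j'$ the polynomial map $x_j^{-1}x_{j'}$ is non-constant, since it is non-trivial and equals $1$ at $0$. Let $t$ tend to infinity along a generic line.
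\end{proof}

\begin{prop}\label{rankzero}
If $k_p=r$ and $G$ is not contracting, then $H^r(S,V)=\{0\}$.
\end{prop}

\begin{proof}
The weights span because $k_p=r$. The case $r=0$ is trivial, as $S$ is not compact. We first show that $H^r(S,W)=\{0\}$. Over $\re$, the module $W$ is coinduced from the analogous module of $\ze^r\ltimes N$, where $\ze^r$ is the cocharacter lattice. So in Steps 1 and 2 we may assume $A=\ze^r$.

\emph{Step 1: $H^r(S,W)$ embeds in $C_0(N)$.} The transform $\sum_af(na)\xi(a)$ identifies $W$ with the space of holomorphic maps from
\[\mathbb D=\{\xi\in\mathrm{Hom}(A,\co^*):-\log|\xi|\in\Omega\}\]
to $C_0(N)$. An element $a$ acts by multiplication by $\xi(a)^{-1}$. The domain $\mathbb D$ is Stein because $\Omega$ is convex.

For a sequence $I$, let $A_I=\bigcap_{i\in I}\ker\alpha_i$. It is a direct summand of $A$ of rank $s\ge r-|I|$, and it acts trivially on the $M_i$ with $i\in I$. Its cohomology with coefficients in $W_I$ is computed by the Koszul complex of the equations of the submanifold $\mathbb D_I=\{\xi\in\mathbb D:\xi|_{A_I}=1\}$. By Cartan's Theorem B and nuclearity it is concentrated in degree $s$. There it consists of the $C_0(N)$-valued maps $f(\xi,x)$ that are holomorphic in $\xi\in\mathbb D_I$, continuous in $x\in\prod_{i\in I}M_i$, and zero when a coordinate of $x$ is zero. For $I=\emptyset$ we get $H^r(A,W)=C_0(N)$.

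Let $I\ne\emptyset$ and $j+|I|\le r$. Then $H^j(A,W_I)$ can be non-zero only if $j=s=r-|I|$. In that case the $\alpha_i$, $i\in I$, are independent, and this space consists of the maps with
\[f(\xi,x)=\xi(a)^{-1}f(\xi,a^{-1}xa)\qquad(a\in A).\]
Take $\xi$ unitary and let $a^{-1}xa$ tend to $0$. We see that $f$ vanishes for unitary $\xi$, hence everywhere. By Lemma \ref{devissage}, $H^r(S,W)$ embeds in $H^r(A,W)$.

\emph{Step 2: the image is zero.} Represent a class by a continuous homogeneous cocycle. Evaluation at $1$ gives a scalar cocycle $c$ on $S^{r+1}$. On simplices of bounded diameter, $c$ decays exponentially in the $A$-coordinate, uniformly in the $N$-coordinate. Fix an $A$-invariant ordered triangulation of $\re^r$ with vertex set $A$. The image of the class in $C_0(N)$ is
\[\varphi(x)=\sum\pm\, c(xa_0,\dots,xa_r),\]
where the sum runs over the $r$-simplices, with their orientation signs. Since $G$ is not contracting, there is $C$ such that each simplex has an index $i$ with $\alpha_i\ge-C$ at all of its vertices.

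Let $D=\sum_xD(x)x\in\co[N]$ be of the form $D_i(1-y_i)$ for every $i$, with $y_i\in Y_i$. Choose a finite set containing the supports of all $D_i$ and $D_iy_i$. For $a\in A$, make this set into a graph by joining $x$ to $xy_i$ whenever $\alpha_i(a)\ge-C$. Choose a point in each component, and let $\kappa_a(x)$ be the point chosen in the component of $x$. The elements $a^{-1}y_ia$ with $\alpha_i(a)\ge-C$ are bounded. So $\kappa_a(x)a$ stays at bounded distance from $xa$. The prism homotopy between the maps $a\mapsto xa$ and $a\mapsto\kappa_a(x)a$ thus pairs with $c$ in an absolutely convergent way. As $c$ is a cocycle,
\[\varphi(x)=\sum\pm\, c(\kappa_{a_0}(x)a_0,\dots,\kappa_{a_r}(x)a_r).\]
For each term there is an index $i$ such that the term is unchanged under $x\mapsto xy_i$. Therefore $\sum_xD(x)\varphi(x)=0$.

Apply this to $nx_1^{-1}D$, with $D$ as in Lemma \ref{ore} and $B$ larger and larger. Since $\varphi\in C_0(N)$, we get $\varphi(n)=0$. Hence $H^r(S,W)=\{0\}$.

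\emph{Step 3: back to $V$.} Let $T$ be a reduction over $\cA_S$ vanishing in degrees $<r$. Let $P$ be one of its rows in degree $r$ and let $c\in C^r(V)$ be a cocycle. We must show that $Pc=0$. Take $\Delta$ as in the proof of Theorem \ref{low} and $\Delta'$ as in Lemma \ref{pointwise}. Approximate $P$ by rows $\pi(u_t)$ as in \eqref{approx}, and put
\[P'=\Delta\Delta'PJ,\qquad P'_t=\Delta\Delta'\pi(u_t)J.\]
Since $\Delta\in\cK$, Lemma \ref{shift} applies to all these rows with common constants. Choose a corresponding $(r-1)$-regular point $\nu\in\Omega$, and take $h$ and $n$ from Lemma \ref{regular}.

In degree $r$ the matrix $J^n-dh$ satisfies $(J^n-dh)d=0$. Its rows, followed by evaluation at $1$, are continuous functionals on $C^r(W)$. They kill the coboundaries, and so by Step 2 they kill all cocycles. By Lemma \ref{pointwise}, each entry of $P_t'$, paired with a test function, maps $c$ to a cocycle with values in $W$. It follows that $(P_t'\star(J^n-dh))c=0$. By dominated convergence the same holds for $P'$. As $P'd=0$, this says that $\Delta\Delta'Pc=0$. Removing the factors one at a time gives $Pc=0$.
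\end{proof}

\subsection{Degrees above the rank}

\begin{prop}\label{above}
Let $F$ be non-Archimedean. Then $H^k(S,V)=\{0\}$ for $k>k_+$. If $k_+=r+1$, then $H^{r+1}(S,V)$ is not Hausdorff.
\end{prop}

\begin{proof}
We may assume $N\ne\{1\}$. By Lemma \ref{restr}, the cohomology vanishes above degree $r+1$, and above degree $r$ in the contracting case. Moreover $H^{r+1}(S,V)$ is the space of $A$-coinvariants of $\widehat V/V^\infty$. The elements of $\widehat V$ are the formal sums $\sum v_n$ with $v_n\in V^{L_n}$, where the compact open subgroups $L_n$ increase to $N$.

Suppose that the weights do not span, and let $a\ne1$ be a central element in $A$. By the mean ergodic theorem, $(1-\pi(a))V^{L_n}$ is dense in $V^{L_n}$. So modulo $(1-a)\widehat V$ we may assume $\|v_n\|\le2^{-n}$, and then $\sum v_n\in V^\infty$. Thus $H^{r+1}(S,V)=\{0\}$.

Suppose now that $k_+=r+1$. For $D$ as in Lemma \ref{ore} and a test function $\psi$ supported in $N$, put
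\[\tau(v)=\sum_{a\in A}\langle\pi(D)\pi(a)v,\psi\rangle.\]
If $v\in V^L$, a term vanishes as soon as $a^{-1}y_ia\in L$ for some $i$. So the sum runs over a region where all the weights are bounded above. As they span $\fa^*$, the function $e^\mu$ is summable there. Hence $\tau$ is an $A$-invariant functional on $V^\infty$, bounded on each $V^L$. Every $a$ satisfies $\alpha_i(a)\ge0$ for some $i$, so $\tau$ vanishes on $V^L$ for large $L$. On the other hand, given $L$, take $B=L$ in Lemma \ref{ore}. Then $\pi(D)1_L\ne0$, and $\tau(1_L)\ne0$ for a suitable $\psi$.

We thus obtain subgroups $L_n$ increasing to $N$ and functionals $\tau_n$ that are non-zero on $V^{L_n}$ and zero on $V^{L_{n+1}}$. They define an $A$-invariant map $\widehat V\to\co^{\mathbb N}$, which is surjective by triangularity. The image of $V^\infty$ consists of sequences dominated by members of a fixed countable family, so it is a proper subspace. Therefore $H^{r+1}(S,V)\ne\{0\}$.

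Finally, the dual complex of $C^*(V)$ computes $H_*(A,((V^*)^\infty)_N)$, which is zero in degree $r+1$. By the Hahn--Banach theorem, the coboundaries are dense in the cocycles of that degree.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Only $j=0$ occurs in the definition of $k_p$. In the real case, take $a$ with all $\alpha_i(a)\ge1$ and $p>\delta(a)$; then $\mu\notin\Pi_j(R)+C_R$ for $j\ge1$. Lemma \ref{weights} now gives $k_p\ge k_-$.

By Theorem \ref{low}, the cohomology in degrees $k\le k_-$ is Hausdorff, and it vanishes unless $k=k_-=r$. In this last case the weights span. The cohomology is then non-zero if $k_+=r$, by Proposition \ref{ranknonzero}, and zero if $k_+=r+1$, by Proposition \ref{rankzero}. The degrees $k_-<k\le r$ are covered by Proposition \ref{torsion}. The degrees $k>r$ are covered by Proposition \ref{above}, and by Lemma \ref{restr} in the real case.
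\end{proof}

\begin{proof}[Proof of Theorem \ref{degtwo}]
If $k_-\le1$, apply Proposition \ref{torsion}. For the vanishing, by Theorem \ref{low} it suffices to show that $k_p\le1$ implies $k_-\le1$. Let $\mu\in\Pi_j(R)+C_R$ with $j+\dim U_R\le1$. If $j=0$, we use Lemma \ref{weights}. If $j=1$, then $F=\re$, $\mu$ is a weight of $\fr/[\fr,\fr]$, and $\fn=\fn_0+\fr$, where $\fn_0$ is the zero weight space. By Engel's theorem the $\mu$-weight space of $\fr/[\fr,\fr]$ has non-zero $\fn_0$-coinvariants. So $\mu$ is zero or a principal weight.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ss}]
All coefficients of $\delta$ in the basis of simple roots are positive. This settles the non-Archimedean case. Let $F=\re$ and $\mu\in\lambda+C_R$ with $\lambda\in\Pi_j(R)$. Let $I$ be the set of simple roots whose root space is not contained in $\fr$. Then $I$ is a basis of $U_R$, and $\fr$ contains the nilradical $\mathfrak u$ of the standard parabolic subalgebra of type $I$. By the Hochschild--Serre spectral sequence, $\lambda$ is congruent modulo $U_R$ to a weight of $H_{j'}(\mathfrak u)$ with $j'\le j$.

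By Kostant's theorem \cite{Ko}, the weights of $H_{j'}(\mathfrak u_\co)$ are, modulo the roots of the Levi factor, of the form $\varrho-w\varrho$. Here $\varrho$ is the half-sum of the positive absolute roots and $w$ has length $j'$. Such an element is a combination of at most $j'$ simple absolute roots, each of which restricts to a simple root or to zero. So $\mu$ lies in the span of at most $j+|I|$ simple roots, and $j+\dim U_R\ge r$. Hence $k_p=r$, and Theorem \ref{low} applies.
\end{proof}

\end{document}
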